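\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{On harmonic functions that vanish on a circular cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic functions of three variables that vanish on a right circular cone. Whether they form a finite-dimensional space has been an open question, even for the cone $X_1^2+X_2^2=2X_3^2$. We prove that the dimension is finite for every circular cone, and that it equals $3$ for this one. The question amounts to deciding how many associated Legendre functions $P_n^m$, that is, Jacobi polynomials with varying parameters, can vanish at a given point. At a zero we express the reciprocal of a contiguous function through a Fourier integral and Laplace integrals. Simple estimates of these integrals show that the contiguous value is exponentially large, while reduction modulo primes shows that it has too few prime divisors. In particular, $P_n^m(1/\sqrt3)=0$ only for $(n,m)=(2,0)$ and $(5,2)$.
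\end{abstract}

\maketitle

\section{Introduction}

Let $P_n$ be the Legendre polynomial of degree $n$. For integers $0\le m\le n$ the associated Legendre functions are
\[
P_n^m(x)=(1-x^2)^{m/2}\frac{d^m}{dx^m}P_n(x),\qquad x\in(-1,1).
\]
The derivative is a multiple of the Jacobi polynomial $P_{n-m}^{(m,m)}$. We ask how many of these functions can vanish at a fixed point $x\in(0,1)$. Since $m$ may grow with $n$, this is a question about Jacobi polynomials with varying parameters.

The question comes from the study of nodal sets. Consider the right circular cone
\[
Z_x=\{X\in\mathbb R^3:\ X_3^2=x^2|X|^2\},
\]
and let $\cH(Z_x)$ be the space of real harmonic functions in the unit ball that vanish on $Z_x$. By separation of variables, $\cH(Z_x)$ is determined by the pairs $(n,m)$ with $P_n^m(x)=0$; this link goes back at least to Armitage \cite{Ar}. The cone $Z_{1/\sqrt3}$ is of special interest, being the zero set of the harmonic polynomial $X_1^2+X_2^2-2X_3^2$. Quadratic divisors of harmonic polynomials were studied by Agranovsky and Krasnov \cite{AK}, and harmonic functions with a common zero set by Logunov and Malinnikova \cite{LM}. Agranovsky raised the question of the harmonic multiples of $X_1^2+X_2^2-2X_3^2$, see \cite[Section 1.5]{ND}. Mangoubi and Weller Weiser \cite{MW} asked whether the harmonic functions vanishing on a quadratic harmonic cone form a finite-dimensional space. They noted that the answer was unknown for every nondegenerate such cone. Our findings compare with earlier work as follows.

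\begin{enumerate}
\item Suppose that $P_n^m(1/\sqrt3)=0$. By \cite[Theorem 2]{MW}, $m$ is even and each $m$ admits at most one $n$. Nguyen-Dang \cite{ND} recently showed that $23m>4(n-1)$ once $n$ is large. These results leave room for infinitely many solutions. We show that there are exactly two, so that $\dim\cH(Z_{1/\sqrt3})=3$.
\item For general $x$, the irreducibility theorems of Deng for $P_n$ and of Nguyen-Dang for its derivatives (see \cite[Section 1.2]{ND}) exclude zeros of large degree when $m/n$ is small. We treat the whole range $0\le m\le n$ and show that $\dim\cH(Z_x)<\infty$ for every $x\in(0,1)$.
\item The result is effective. The degree of any one nonzero polynomial in $\cH(Z_x)$ bounds the degrees of all the others.
\end{enumerate}

Our analytic tool comes from Szehr and Zarouf \cite{SZ}. They split a contour integral for Jacobi polynomials with a varying parameter into a Fourier integral over a circle and a Laplace integral over a real segment. A suitable choice of the radius then gives simple exponential upper bounds. For integer parameters their Laplace term drops out. We apply this splitting to the second solution of the contiguous relation, for which the real segments survive. At a zero of $P_n^m$, a Wronskian identity turns the resulting upper bound into a \emph{lower} bound for $|P_n^{m+1}|$. This bound holds for all parameters, including those near the turning points.

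We then compare this lower bound with the prime factorization of the same value. A comparison of real and $p$-adic sizes, applied to resultants of factors, also underlies the work of Deng and Nguyen-Dang. Functions of the second kind and differential equations modulo $p$ appear in \cite{ND} as well. The $2$-adic step in Section~\ref{small} follows the Hensel-type idea of \cite{MW}.

Section~\ref{main} states the results and the integral representation. The integrals are estimated in Section~\ref{analysis} and the prime divisors in Section~\ref{arith}. Section~\ref{proofs} contains the proofs of the theorems, which use no machine computation. Section~\ref{ext} discusses other dimensions and other cones.

\section{Main results}\label{main}

\subsection{On harmonic functions vanishing on a circular cone}

\begin{thm}\label{cone}
Let $x\in(0,1)$.
\begin{enumerate}
\item The space $\cH(Z_x)$ is finite-dimensional and consists of polynomials. If it contains a nonzero polynomial of degree $N$, then all its elements have degree at most $CN^3$, where $C$ is an effective absolute constant.
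\item Put $q_0=X_1^2+X_2^2-2X_3^2$. A basis of $\cH(Z_{1/\sqrt3})$ is
\[
q_0,\qquad X_1X_2X_3\,q_0,\qquad (X_1^2-X_2^2)X_3\,q_0 .
\]
\end{enumerate}
\end{thm}

We deduce this from a statement about zeros. Throughout the article we write
\[
\beta=\frac{2x}{\sqrt{1-x^2}},\qquad \Delta=\beta^2+4,\qquad k=n-m,\qquad l=n+m,
\]
and $k=2h+\epsilon$ with $\epsilon\in\{0,1\}$. If $P_n^m(x)=0$, then $\beta$ is algebraic. In that case let $S$ be the finite set of rational primes that lie below a prime of $\mathbb Q(\beta)$ at which $\beta$ or $\Delta$ is not a unit. This set depends only on $x$.

\begin{thm}\label{zeros}
Let $x\in(0,1)$ and $0\le m\le n$.
\begin{enumerate}
\item If $P_n^m(x)=0$ then, with an effective absolute constant $C_0$,
\[
\tfrac12nx^2<n-m\le C_0(|S|+1)\log n .
\]
\item $P_n^m(1/\sqrt3)=0$ if and only if $(n,m)=(2,0)$ or $(n,m)=(5,2)$.
\end{enumerate}
\end{thm}

\begin{rem}
The value $x=0$ must be excluded. The cone is then a plane, and $P_n^m(0)=0$ whenever $n-m$ is odd.
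\end{rem}

\begin{rem}
The degree bound in Theorem~\ref{cone} must grow at least linearly. For $N\ge2$ and $x^2=1/(2N-1)$, formula \eqref{sum} below shows that both $P_N^{N-2}(x)$ and $P_{3N-1}^{3N-4}(x)$ vanish.
\end{rem}

\subsection{An integral representation at a zero}

Define the numbers $T(n,j)$ by
\[
\phi(z)=1+\beta z-z^2,\qquad \phi(z)^n=\sum_j T(n,j)z^j .
\]
With $z=-ie^{i\theta}$, Laplace's classical formula for $P_n^m$ reads
\begin{equation}\label{laplace}
T(n,k)=\frac{n!}{l!}\,\Delta^{n/2}P_n^m(x).
\end{equation}
The multinomial theorem gives
\begin{equation}\label{sum}
T(n,k)=(-1)^h\beta^\epsilon\frac{n!}{h!\,(h+m)!}\sum_{s=0}^h\frac{(-\beta^2)^s\,s!^2}{(2s+\epsilon)!}\binom hs\binom{h+m}s .
\end{equation}
As a polynomial in $\beta$, $T(n,k)$ has integer coefficients and degree $k$. All its roots are real by \eqref{laplace}, because $P_n^m$ has $k$ zeros in $(-1,1)$. To include the conjugates of $\beta$, we now allow $\beta$ to be any nonzero real number.

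The function $f=\phi^n$ satisfies $\phi f'=n\phi'f$. Hence $T_j=T(n,j)$ obeys
\begin{equation}\label{rec}
(j+1)T_{j+1}=(n-j)\beta\,T_j-(2n+1-j)T_{j-1}.
\end{equation}
Since $T_0=1$ and $T_1=n\beta$, the equation $T(n,k)=0$ forces $k\ge2$. We shall study the contiguous value
\[
g=T(n,k-1).
\]
Let $z_-<0<z_+$ be the roots of $\phi$, so that $z_+z_-=-1$ and $z_+-z_-=\sqrt\Delta$.

\begin{lem}[Integral representation]\label{rep}
Let $1\le k\le n$, $\rho>0$ and $w(z)=\phi(z)^nz^{-k}$. Put
\begin{equation}\label{Q}
Q=-i\int_0^\pi w(\rho e^{i\theta})\,d\theta+\int_\rho^{z_+}w(t)\frac{dt}t-\int_\rho^{|z_-|}w(-t)\frac{dt}t .
\end{equation}
If $T(n,k)=0$, then
\[
gQ=-\Delta^{n+1/2}\frac{n!^2}{k!\,(l+1)!}.
\]
In particular $g\ne0$.
\end{lem}

\begin{proof}
Let $\Gamma$ run along the real axis from $z_-$ to $-\rho$, along the upper semicircle to $\rho$, and along the real axis to $z_+$. Put $Q_j=\int_\Gamma\phi^nz^{-j-1}dz$. Then $Q=Q_k$. We have
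\[
\frac d{dz}\big(\phi^{n+1}z^{-j-1}\big)=\phi^nz^{-j-2}\big((n-j)\beta z-(2n+1-j)z^2-(j+1)\big),
\]
and $\phi$ vanishes at both ends of $\Gamma$. So $(Q_j)$ also satisfies \eqref{rec}. It follows that $W_j=T_jQ_{j-1}-T_{j-1}Q_j$ satisfies $(j+1)W_{j+1}=(2n+1-j)W_j$. Euler's beta integral gives
\[
W_0=\int_{z_-}^{z_+}\phi^n\,dz=\Delta^{n+1/2}\frac{n!^2}{(2n+1)!}.
\]
Finally $-gQ=W_k=\binom{2n+1}kW_0$.
\end{proof}

\section{Analysis of the integral representation}\label{analysis}

Differentiation gives
\begin{equation}\label{saddle}
\frac{zw'(z)}{w(z)}=-\frac{lz^2-m\beta z+k}{\phi(z)} .
\end{equation}
We first show that zeros occur only when the two saddle points are not real.

\begin{lem}\label{osc}
If $T(n,k)=0$, then $m^2\beta^2<4kl$. Equivalently, $kl>n^2x^2$, where $x^2=\beta^2/\Delta$.
\end{lem}

\begin{proof}
Replacing $z$ by $-z$, we may assume $\beta>0$. Suppose that $m^2\beta^2\ge4kl$. Then $m\ge1$, and for $1\le j<k$ we have
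\[
j(2n+1-j)\le k(l+2)\le kl(1+2/m)\le m(m+2)\beta^2/4 .
\]
We claim that $T_j\ge\frac{m\beta}{2j}T_{j-1}>0$ for $1\le j\le k$. This is clear for $j=1$. If it holds for some $j<k$, then \eqref{rec} gives
\[
(j+1)T_{j+1}\ge\Big(m+1-\frac{m+2}2\Big)\beta T_j=\frac{m\beta}2T_j .
\]
So $T_k>0$, a contradiction. The second form follows from $m^2=n^2-kl$.
\end{proof}

In the rest of this section we assume $T(n,k)=0$. We choose the circle through the saddle points, and put
\[
\rho=\sqrt{k/l},\qquad H=\Big(\frac{\Delta^nn^{2n}}{k^kl^l}\Big)^{1/2}.
\]

\subsection{The Fourier integral}
A direct computation gives
\[
|\phi(\rho e^{i\theta})|^2=\tfrac14\Delta(1+\rho^2)^2-\big(2\rho\cos\theta-\tfrac12\beta(1-\rho^2)\big)^2\le\Delta n^2/l^2 .
\]
Hence $|w|\le H$ on the circle. The first term of \eqref{Q} has modulus at most $\pi H$.

\subsection{The Laplace integrals}
By \eqref{saddle} and Lemma~\ref{osc}, $w$ is monotone between $\rho$ and $z_+$, and between $-\rho$ and $z_-$. It vanishes at $z_\pm$, so $|w|\le H$ on both segments. Since $z_+|z_-|=1$ and $|z_\pm|\le\sqrt\Delta$, their total length for the measure $dt/t$ is
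\[
\Big|\log\frac{z_+}\rho\Big|+\Big|\log\frac{|z_-|}\rho\Big|=2\max\Big(|\log z_+|,\log\frac1\rho\Big)\le\log\max(\Delta,l/k).
\]

\begin{prop}\label{lower}
If $T(n,k)=0$, then
\[
|g|\ge\frac{\sqrt\Delta\;H}{2n\big(\pi+\log\max(\Delta,l/k)\big)}\qquad\text{and}\qquad H\ge\Big(\frac\Delta4\Big)^{n/2}\binom nh .
\]
In particular $\log|g|\ge\log H-\cO(\log n)$, with an absolute implied constant.
\end{prop}

\begin{proof}
We have just seen that $|Q|\le H(\pi+\log\max(\Delta,l/k))$. The sequence $j!/j^j$ is log-concave, because its successive ratios $(1+1/j)^{-j}$ decrease. Therefore $\Delta^nn!^2/(k!\,l!)\ge H^2$. The first bound now follows from Lemma~\ref{rep} and $l+1\le2n$. The second follows from $\binom nh(k/l)^{k/2}\le\binom nh(k/l)^h\le(1+k/l)^n$.
\end{proof}

\section{Simple estimates at the primes}\label{arith}

We continue to assume $T(n,k)=0$. Let $v$ be a valuation of $\mathbb Q(\beta)$ above a prime $p$, normalized by $v(p)=1$. We call $q=p^i$, $i\ge1$, a \emph{level} of $v$ if $i-1<v(g)$. Thus $v(g)$ is at most the number of levels.

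\begin{prop}\label{local}\leavevmode
\begin{enumerate}
\item For every $v$ we have $v(g)\le(k-1)\min(0,v(\beta))+\log_p(2n)$.
\item Let $p\notin S$ and let $q$ be a level of $v$. Write $n=Lq+r$ with $0\le r<q$. Then $v(T(L,J))>0$ for every integer $J\ge0$ with
\begin{equation}\label{range}
k-2-2r<Jq\le k .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Assume first that $v(\beta)\ge0$. Let $q=p^i$ be a level, and write $n=Lq+r$ with $0\le r<q$. We work over the valuation ring of $v$, and a bar denotes reduction to its finite residue field.

The polynomial $F=\sum_{j\le k-2}T_jz^j$ is congruent to $\phi^n$ modulo $(g,z^{k+1})$. Since $\phi F'-n\phi'F$ has degree at most $k-1$, all its coefficients are divisible by $g$. The power series $G=F\phi^{-r}=\sum G_jz^j$ satisfies
\[
\phi^{r+1}G'=(\phi F'-n\phi'F)+Lq\,\phi'F .
\]
So $v(jG_j)\ge\min(v(g),i)>i-1$ for all $j$. Consequently $\bar G_j=0$ unless $q\mid j$. The polynomial $\bar F\bar\phi^{\,q-r}=\bar G\bar\phi^{\,q}$ therefore contains only powers of $z^q$, and there is a polynomial $R$ with
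\begin{equation}\label{power}
\bar F\,\bar\phi^{\,q-r}=R^q .
\end{equation}

(1) Let $\zeta$ be a root of $\bar\phi$, of multiplicity $e\in\{1,2\}$. Let $\mu$ be its multiplicity in $\bar F$. By \eqref{power}, $\mu\equiv en\pmod q$. Since $0\le\mu\le k-2<n$, we get $q\le en-\mu\le2n$. This proves (1) when $v(\beta)\ge0$. When $v(\beta)<0$, apply the same argument to $\phi(z/\beta)=1+z-\beta^{-2}z^2$, whose reduction is nonconstant. This replaces $g$ by $g/\beta^{k-1}$.

(2) Now $\bar\phi$ has two simple roots. By \eqref{power} both are roots of $R$. Hence $\bar G=(R/\bar\phi)^q$ is a polynomial, and its degree is at most $k-2-2r$. On the other hand $\bar G\equiv\bar\phi^{\,Lq}$ modulo $z^{k+1}$. For $Jq\le k$ the coefficient of $z^{Jq}$ in $\bar G$ is thus the reduction of $T(L,J)^q$. It vanishes under \eqref{range}.
\end{proof}

Let $\cQ$ be the set of all levels of all valuations above primes outside $S$. For a set $A$ of prime powers put $\Lambda(A)=\sum_{p^i\in A}\log p$. For $0\le b\le a$ let $\cC(a,b)$ be the set of prime powers $q$ with $(a\bmod q)<(b\bmod q)$. Legendre's formula gives
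\begin{equation}\label{kummer}
\Lambda(\cC(a,b))=\log\binom ab .
\end{equation}
We abbreviate $\cC=\cC(n,h)$. For $q\in\cQ$ we write $L=\fl{n/q}$, and $v$ denotes a valuation with level $q$.

\begin{lem}\label{nocarry}
If $q\in\cQ\setminus\cC$, then $J=2\fl{h/q}$ satisfies \eqref{range}. Hence $v(T(L,J))>0$, $J\ge2$ and $q\le h$.
\end{lem}

\begin{proof}
We have $r\ge h-Jq/2$, so $k-2-2r<Jq\le k$. The case $J=0$ is impossible because $T(L,0)=1$.
\end{proof}

We shall use the prime number theorem, and the bound $\psi(t)<1.04\,t$, $t>0$, for Chebyshev's function $\psi(t)=\sum_{p^i\le t}\log p$, see \cite[Theorem 12]{RS}.

\section{Proofs of Theorems \ref{cone} and \ref{zeros}}\label{proofs}

\subsection{Proof of Theorem~\ref{zeros}, point (1)}
The lower bound follows from Lemma~\ref{osc} and $l\le2n$. We turn to the upper bound. All implied constants are absolute.

Let $\langle\cdot\rangle$ denote the average over the embeddings of $\mathbb Q(\beta)$ into $\mathbb C$, and put $u=\langle\log|\beta|\rangle$. For $\gamma\ne0$ the product formula expresses $\langle\log|\gamma|\rangle$ as the sum over $p$ of $\log p$ times a weighted average of the $v(\gamma)$, $v\mid p$. Apply it to $g$ and to $\beta$. Proposition~\ref{local}(1) then gives
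\[
\langle\log|g|\rangle\le\Lambda(\cQ)+(k-1)\min(0,u)+|S|\log(2n).
\]
Every conjugate of $\beta$ is a nonzero real root of $T(n,k)$, so Proposition~\ref{lower} applies to it. We have $\Delta/4\ge1$, and $\Delta/4\ge\frac54|\beta|^{2/5}$ by the arithmetic-geometric mean inequality. With $n_*=\min(n,5(k-1))$ this yields
\[
\frac n2\Big\langle\log\frac\Delta4\Big\rangle\ge\frac{n_*}2\log\frac54+\frac{n_*u}5\ge\frac{n_*}9+(k-1)\min(0,u).
\]
Comparing the two estimates for $\langle\log|g|\rangle$ and using \eqref{kummer}, we obtain
\begin{equation}\label{balance}
\tfrac19\min(n,5k)+\Lambda(\cC\setminus\cQ)\le\Lambda(\cQ\setminus\cC)+\cO\big((|S|+1)\log n\big).
\end{equation}
By Lemma~\ref{nocarry}, $\Lambda(\cQ\setminus\cC)\le\psi(h)<0.52k$. Since $5/9>0.52$, this finishes the proof when $n\ge5k$.

Assume now that $n<5k$, so that $s=l/k\in[1,9)$. We may suppose that $k$ is large.

\emph{An upper bound for $\Lambda(\cQ\setminus\cC)$.} Proper prime powers and primes below $\sqrt{2n}$ contribute $\cO(\sqrt k)$. Let $p>\sqrt{2n}$ be a prime in $\cQ\setminus\cC$, and put $K=\fl{k/p}$. Then $2\le K\le L$ and $2L<p$. If $K$ were odd, Lemma~\ref{nocarry} would show that both $K-1$ and $K$ satisfy \eqref{range}. So $T(L,K-1)$ and $T(L,K)$ would both reduce to zero. Running \eqref{rec} downwards, with $L$ in place of $n$, would give the same for $T(L,0)=1$. Hence $K$ is even. By the prime number theorem,
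\[
\Lambda(\cQ\setminus\cC)\le k\sum_{j\ge1}\Big(\frac1{2j}-\frac1{2j+1}\Big)+o(k)=(1-\log2)k+o(k).
\]

\emph{A lower bound for $\Lambda(\cC\setminus\cQ)$.} Let $p$ be a prime with $k/2<p\le k$ and $\fl{l/p}$ odd. Write $l=(2L-1)p+l_0$ with $0\le l_0<p$. Then
\[
n=Lp+r,\qquad 2r=k-p+l_0,\qquad 0\le r<p .
\]
So $J=1$ satisfies \eqref{range} with $q=p$. If $p\notin S$, then $T(L,1)=L\beta$ is a unit above $p$, because $1\le L<10$. Hence $p\notin\cQ$. Moreover $2r\le k-1$, so $r<h<p$ unless $p\mid l+1$. Thus $p\in\cC\setminus\cQ$ unless $p\mid l+1$. The primes in question fill a bounded number of intervals. Uniformly in $s$, we therefore have
\[
\Lambda(\cC\setminus\cQ)\ge kI(s)-o(k),\qquad I(s)=s\int_s^{2s}\mathbf 1_{\{\fl t\text{ odd}\}}\frac{dt}{t^2}.
\]

It remains to compare constants. We have $I(s)\ge1/4$ on $[1,3/2]$, and $I(s)=1/2-s/6$ on $[3/2,2]$. The interval $3\le t<4$ gives $I(s)\ge1/6$ on $[2,3]$. The interval $5\le t<6$ gives $I(s)\ge1/10$ on $[3,5]$. In each of these cases, and also for $s\ge5$,
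\[
\frac n{9k}+I(s)=\frac{1+s}{18}+I(s)>0.32 .
\]
Since $1-\log2<0.31$, inequality \eqref{balance} gives $k=\cO((|S|+1)\log n)$. All estimates used are effective. \qed

\subsection{Proof of Theorem~\ref{zeros}, point (2): large degrees}
Now $\beta=\sqrt2$, $\Delta=6$ and $S=\{2,3\}$. From \eqref{rec} or \eqref{sum} we find
\begin{equation}\label{values}
\begin{gathered}
T(L,1)=\sqrt2\,L,\qquad T(L,2)=L(L-2),\qquad T(L,3)=\tfrac{\sqrt2}3L(L-1)(L-5),\\
T(L,4)=\tfrac16L(L-1)(L^2-11L+21),\\
T(5,5)=-6\sqrt2,\qquad T(7,6)=21,\qquad T(8,6)=-112,\qquad T(9,6)=-420 .
\end{gathered}
\end{equation}
In particular $T(2,2)=T(5,3)=0$, which are the two claimed zeros.

Suppose that $T(n,k)=0$ with $n\ge194$. Lemma~\ref{osc} gives $12kl>(k+l)^2$, so $l/k<10$. The number $g^2$ is an integer. Propositions~\ref{lower} and \ref{local}(1) yield
\begin{equation}\label{explicit}
\log H-\log(5n)\le\log|g|\le2\log(2n)+\Lambda(\cQ).
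\end{equation}
We record two facts. First, $\cQ$ contains none of $2,4,8,16,3,9$. Hence
\begin{equation}\label{tail}
\Lambda(\cQ\cap[1,t])\le1.04\,t-\log144\qquad(t\ge16).
\end{equation}
Second, $T(2,1)=2\sqrt2$ is a unit outside $S$, so $J=1$ cannot satisfy \eqref{range} when $L=2$. With $r=n-2q$ this says
\begin{equation}\label{two}
q\in\cQ,\quad q\le k,\quad L=2\quad\Longrightarrow\quad q>l/3 .
\end{equation}

\emph{Case 1: $k\le4n/5$.} Let $q\in\cQ\setminus\cC$ with $q>n/10$. By Lemma~\ref{nocarry}, $q\le h\le2n/5$ and $v(T(L,J))>0$, where $J=2\fl{h/q}\in\{2,4,6\}$. Also $\fl{5J/4}\le L\le9$. The case $L=2$ is excluded by \eqref{two}, because $l/3\ge2n/5$. For $L=5,\dots,9$ the quadratic $L^2-11L+21$ takes the values $-9,-9,-7,-3,3$. So by \eqref{values}, each remaining $T(L,J)$ is a nonzero integer with no prime factor above $7$. Thus $q$ is a power of $5$ or $7$, and $(n/10,2n/5]$ contains at most one power of each. By \eqref{kummer} and \eqref{tail},
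\[
\Lambda(\cQ)\le\log\binom nh+0.104\,n+\log\frac{35}{144}.
\]
Since $H\ge(3/2)^{n/2}\binom nh$, inequality \eqref{explicit} gives $0.098\,n\le\log(5n^3)$. This is false for $n\ge194$.

\emph{Case 2: $k>4n/5$.} Let $q\in\cQ\setminus\cC(n,k)$ with $q>n/6$, and put $K=\fl{k/q}$. Then $r\ge k-Kq$, so $K$ satisfies \eqref{range} and $v(T(L,K))>0$. Here $L\le5$ and $K\in\{L-1,L\}$. By \eqref{values} there are three possibilities:
\begin{itemize}
\item $(L,K)=(4,4)$, where $T=-14$ and $q$ is a power of $7$;
\item $(L,K)=(5,4)$, where $T=-30$ and $q$ is a power of $5$;
\item $(L,K)=(2,2)$.
\end{itemize}
The first two occur for at most one $q$ each. In the third, $l/3<q\le h$ by \eqref{two}. Since $h-q<n/6<\fl{l/3}$, we then have $q\in\cC(h,\fl{l/3})$. The binomial theorem gives
\[
\binom nk\le8^n7^{-k},\qquad \binom h{\fl{l/3}}\le6\cdot7^{k/2}6^{-l/3}.
\]
The last bound exceeds $1$, so it may also be used when the third possibility does not occur. As $8^n7^{-k/2}6^{-l/3}\le(8\cdot42^{-2/5})^n<e^{0.585n}$, we obtain
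\[
\Lambda(\cQ)\le0.585\,n+0.174\,n+\log\frac{6\cdot35}{144}.
\]
On the other hand,
\[
\log H\ge\tfrac n2\big(\log6-\tfrac45\log\tfrac45-\tfrac65\log\tfrac65\big)>0.875\,n .
\]
Now \eqref{explicit} gives $0.116\,n\le\log(30n^3)$. This is again false for $n\ge194$.

\subsection{Proof of Theorem~\ref{zeros}, point (2): small degrees}\label{small}
We treat $n\le193$ by congruences.

\begin{lem}\label{dyadic}
If $\beta=\sqrt2$ and $T(n,k)=0$, then $h$ is odd and $n\equiv2+3\epsilon\pmod{32}$.
\end{lem}

\begin{proof}
By \eqref{sum}, $y_1=h+m$ is a root of
\[
E(y)=\sum_{s=0}^h(-1)^s\binom hs\frac{y(y-1)\cdots(y-s+1)}{(2s-1+2\epsilon)!!},
\]
where $(-1)!!=1$. The coefficients of $E$ are $2$-adic integers. At an integer $y$, the term of index $s$ is $2$-adically divisible by $s!$. So $E(y_1)\equiv1+hy_1\pmod2$, and both $h$ and $y_1$ are odd. For odd $y$ the terms with $s\ge4$ have even derivative, and
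\[
E'(y)\equiv h+\binom h2+\binom h3=h+\binom{h+1}3\equiv1\pmod2 .
\]
Put $y_0=2+2\epsilon-h$, an odd integer. By Taylor's formula, $E(y_0)=E(y_0)-E(y_1)$ is $y_0-y_1$ times a $2$-adic unit. Since $y_1-y_0=n-2-3\epsilon$, it suffices to show that $32\mid E(y_0)$.

For even $s$, the terms of index $s$ and $s+1$ in $E(y_0)$ add up to the term of index $s$ times
\[
1-\frac{(h-s)(y_0-s)}{(s+1)(2s+1+2\epsilon)} .
\]
This factor is even, so the pairs with $s\ge6$ are divisible by $32$. For $s=4$ the factor is divisible by $4$, because $hy_0\equiv1+2\epsilon\equiv45+10\epsilon\pmod4$. So this pair is divisible by $32$ as well. The terms with $s\le3$ add up to
\[
\frac{U(U^2+13U+76)}{90}\quad(\epsilon=0),\qquad\frac{V(V^2+19V+144)}{630}\quad(\epsilon=1),
\]
where $U=(h-1)^2$ and $V=(h-1)(h-3)$. We have $8\mid V$, and either $16\mid U$ or $U\equiv4\pmod{32}$. In every case the numerator is divisible by $64$.
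\end{proof}

For $n=2$ and $n=5$ the lemma leaves only $k=2$ and $k=3$, respectively. It remains to exclude
\begin{equation}\label{list}
n\in\{34,37,66,69,98,101,130,133,162,165\}.
\end{equation}
The integer $2^{k/2}T(n,k)$ is the coefficient of $z^k$ in $\Phi^n$, where
\[
\Phi(z)=1+2z-2z^2=(1+z)^2-3z^2 .
\]
It equals $\sum_j(-3)^j\binom nj\binom{2n-2j}{k-2j}$. After division by $\binom{2n}k$, the equation $T(n,k)=0$ becomes
\begin{equation}\label{triadic}
1-t_1+t_2-\dots=0,\qquad t_j=\frac{3^j\,(2j)!\,\binom k{2j}}{2^j\,j!\,(2n-1)(2n-3)\cdots(2n-2j+1)} .
\end{equation}
Let $M_j$ be the largest $3$-adic valuation of the $j$ odd factors $2n-1,\dots,2n-2j+1$. Remove one factor that attains it. Each other factor has valuation at most that of its distance to the removed one. So their product has valuation at most $v_3((j-1)!)$, and
\[
v_3(t_j)\ge d_j-M_j,\qquad d_j=j+v_3\Big(j\binom{2j}j\Big).
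\]
Here $d_1=1$, $d_2=3$, $d_3=d_4=4$, and $d_j\ge6$ for $j\ge5$.

For $n$ in \eqref{list} we have $M_4\le3$, and $M_j\le5$ for all $j\le h$. Hence $3\mid t_j$ for $j\ge3$. Also $3\mid t_1$ unless $n=98$ or $101$, and $3\mid t_2$ unless $n=69$. By \eqref{triadic}, only these three degrees remain.
\begin{enumerate}
\item If $n=98$, then $t_1=k(k-1)/130$. We would need $k(k-1)\equiv1\pmod3$, which is impossible.
\item If $n=101$, then $M_4=1$ and all $M_j\le4$. So $9\mid t_j$ for $j\ge2$, while $t_1=k(k-1)/134$. We would need $k(k-1)\equiv8\pmod9$, that is, $(2k-1)^2\equiv6\pmod9$. This is impossible.
\item If $n=69$, then $t_2=\binom k4/685$. So $\binom k4\equiv2\pmod3$, which means $k\equiv5$ or $7\pmod9$. Lemma~\ref{dyadic} gives $k\equiv3\pmod4$, and Lemma~\ref{osc} excludes $k=7$. Thus $k\in\{23,43,59\}$. Modulo $23$, $47$ and $59$, the polynomial $\Phi(z)^{69}$ equals, respectively,
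\[
\Phi(z^{23})^3,\qquad\Phi(z)^{22}\Phi(z^{47}),\qquad\Phi(z)^{10}\Phi(z^{59}).
\]
The respective coefficients of $z^{23}$, $z^{43}$ and $z^{59}$ are $6$, $44(-2)^{21}$ and $2$. None of them is divisible by the corresponding prime.
\end{enumerate}
This completes the proof of Theorem~\ref{zeros}. \qed

\subsection{Proof of Theorem~\ref{cone}}
Expand an element of $\cH(Z_x)$ into homogeneous harmonic polynomials. Restriction to the rays of the cone shows that each of them vanishes on $Z_x$. In spherical coordinates, the one of degree $n$ is
\[
|X|^n\sum_{m=0}^nP_n^m(\cos\theta)\,(a_m\cos m\varphi+b_m\sin m\varphi).
\]
It vanishes for $\cos\theta=\pm x$ exactly when $P_n^m(x)=0$ for each $m$ with $(a_m,b_m)\ne(0,0)$. By Theorem~\ref{zeros}(1) there are only finitely many such pairs $(n,m)$. So $\cH(Z_x)$ is finite-dimensional and consists of polynomials.

For $x=1/\sqrt3$ the pairs are $(2,0)$ and $(5,2)$. The polynomials $P_2(t)$ and $P_5''(t)$ are proportional to $3t^2-1$ and $t(3t^2-1)$. This gives the basis in point (2).

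It remains to prove the degree bound. If $\cH(Z_x)$ contains a nonzero polynomial of degree $N$, then $T(N,k)=0$ for some $2\le k\le N$. Regard the sum in \eqref{sum}, with $n=N$, as a polynomial in $\beta^2$. For $p>2N$ all its coefficients are $p$-adic units, so its roots are units. For $\beta=2i$ we have $\phi=(1+iz)^2$ and $T(N,k)=i^k\binom{2N}k$. So its value at $-4$ is a unit too, and $\Delta$ is a unit above $p$. Hence $|S|\le\pi(2N)$.

The roots of this polynomial are positive, and their reciprocals add up to
\[
\frac{h(h+m)}{(2+\epsilon)!}\le\frac{N^2}8 .
\]
So $x^{-2}=1+4\beta^{-2}\le N^2$. By Theorem~\ref{zeros}(1), every degree $n$ occurring in $\cH(Z_x)$ satisfies $n/\log n=\cO(N^3/\log N)$. Therefore $n=\cO(N^3)$. \qed

\section{Extensions}\label{ext}

\subsection{Circular cones in higher dimensions}
Consider the cone $X_d^2=x^2|X|^2$ in $\mathbb R^d$, with $d\ge3$ and $x\in(0,1)$. Separation of variables leads to the Gegenbauer polynomials $C_k^{(j+d/2-1)}(x)$, $j,k\ge0$. For odd $d$ these are proportional to the $m$-th derivative of $P_{k+m}$, where $m=j+(d-3)/2$. Theorem~\ref{zeros} therefore gives finite dimension for every circular cone in every odd dimension.

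The statement fails for $d=4$. The functions $|X|^n\sin((n+1)\theta)/\sin\theta$ are harmonic polynomials in $\mathbb R^4$. Infinitely many of them vanish on any circular cone whose angle is a rational multiple of $\pi$.

\subsection{Other quadratic cones}
For a non-circular quadratic cone in $\mathbb R^3$, Lam\'e polynomials take the place of $P_n^m$. Our proof rests on the generating function $\phi^n$ and does not cover this case.

\end{document}
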